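\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\restatedname}{}
\newtheorem*{restatedinner}{\restatedname}
\newenvironment{restated}[1]{\renewcommand{\restatedname}{Theorem~\ref{#1}}\begin{restatedinner}}{\end{restatedinner}}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\begin{abstract}
We study the problem of delivering packets along prescribed paths of congestion $C$ and dilation $D$ in an $n$-node network. Random delays solve it in $O(C + D\log n)$ steps, but for arbitrary paths no deterministic distributed algorithm was known to do essentially better than the trivial $O(CD)$. We give a deterministic algorithm taking $O(C + D \log^{10} n)$ steps. It needs no advance knowledge of the topology or the paths. It is not stateless: nodes exchange control messages, which are no longer than the route in a packet header and are charged to the run-time. In the CONGEST model, we schedule broadcasts and convergecasts on an arbitrary family of trees deterministically in $O(C \log D + D \log^{10} n)$ rounds.

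Our second result is a deterministic $O(\log^2 \Delta \log n)$-round CONGEST algorithm for distance-2 coloring with $\Delta^2+1$ colors; earlier deterministic algorithms took time polynomial in $\Delta$. Together with the scheduling algorithm, it solves $(\deg+1)$-list-coloring of any virtual graph in $(C+D)\polylog n$ rounds, which is optimal up to the polylogarithmic factor.
\end{abstract}

\title[Deterministic packet scheduling and distance-2 coloring]{Deterministic distributed algorithms for packet scheduling and distance-2 coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
Consider a network $G$ with $n$ nodes and a collection of packets, each of which must travel along a prescribed simple path. In one step, a link can carry one packet in each direction. The \emph{congestion} $C$ is the largest number of paths through a link, and the \emph{dilation} $D$ is the largest length of a path. Delivery takes $\Omega(C+D)$ steps, and Leighton, Maggs \& Rao \cite{lmr} showed that a schedule of length $O(C+D)$ always exists.

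If the nodes must find the schedule themselves, the known bounds depend heavily on randomness. Giving each packet a random initial delay delivers everything in $O(C + D \log n)$ steps with high probability \cite{lmr}. Without randomness, greedy forwarding takes $O(CD)$ steps, and Haeupler et al.\ \cite{hprsz} point out that no deterministic local algorithm has improved on this by more than a polylogarithmic factor. Our main result closes this gap, up to such a factor, for nodes that have memory and can exchange control messages with their neighbors.

\begin{theorem}[Simplified]
\label{thm:packets}
There is a deterministic distributed algorithm which delivers packets along arbitrary paths, initially known only to their sources, in $O(C + D \log^{10} n)$ steps.
\end{theorem}

This is within a constant factor of the best offline schedule whenever $C \geq D \log^{10} n$. A control message here has at most the length of the route carried by a packet, and it occupies a link for one step just as a packet does.

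In the CONGEST model a message is too short to hold a route. Paths are instead stored in the network, with every node knowing only its predecessor and successor. We handle this setting too, and we allow rooted trees in place of paths.

\begin{theorem}[Simplified]
\label{thm:trees}
For any family of rooted trees of congestion $C$ and depth $D$, there is a deterministic $O(C \log D + D \log^{10} n)$-round CONGEST algorithm to perform a broadcast or convergecast on all the trees.
\end{theorem}

\subsection{Packet scheduling}
The randomized problem is well understood. Rabani \& Tardos \cite{rt} and Ostrovsky \& Rabani \cite{or} brought the on-line bound down to $O(C + D + \log^{1+\epsilon} n)$. Ghaffari \cite{gha} extended random delays to arbitrary distributed algorithms, and Haeupler, Hershkowitz \& Wajc \cite{hhw} studied schedules for trees.

The deterministic results need structure in the paths. If all the trees are subtrees of a single rooted tree, then a priority rule takes $O(C+D)$ rounds \cite{hiz}. The closest earlier result is that of \cite{hprsz}: for any \emph{fixed} set of polynomially many paths, there exist forwarding rules which deliver every subset of it in $(C+D)\polylog n$ steps. These rules are obtained by the probabilistic method and depend on the set of paths. Algorithms which construct their own paths in an unknown network, such as deterministic expander routing \cite{chs}, have had to pay the product $CD$. Table~\ref{tab} lists the main bounds, with constant factors omitted.

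\begin{table}[h]
\centering
\small
\begin{tabular}{|l|l|l|l|l|}
\hline
Ref & Type & Model & Input & Time \\
\hline\hline
Greedy & Det & SF & any paths & $CD$ \\
\hline
\cite{lmr} & Rand & SF & any paths & $C + D \log n$ \\
\hline
\cite{or} & Rand & SF & any paths & $C + D + \log^{1+\epsilon} n$ \\
\hline
\cite{gha} & Rand & CONGEST & any algorithms & $C + D \log^2 n$ \\
\hline
\cite{hiz} & Det & CONGEST & subtrees of one tree & $C + D$ \\
\hline
\cite{hprsz} & Det & SF & paths from a known small set & $(C+D)\polylog n$ \\
\hline\hline
This paper & Det & SF with control & any paths & $C + D \log^{10} n$ \\
\hline
This paper & Det & CONGEST & any trees & $C \log D + D \log^{10} n$ \\
\hline
\end{tabular}
\vspace{1mm}
\caption{Distributed scheduling algorithms. SF stands for store-and-forward.}
\label{tab}
\end{table}

The model matters here. The rules of \cite{hprsz} are \emph{stateless}: a decision depends only on the time and on the packets waiting at the node. Our algorithms use memory and two-way communication, and we do not resolve whether stateless rules exist for arbitrary paths. Some look-ahead is unavoidable, since deterministic strategies which ignore the future routes of the packets can require $\Omega(CD/\log C)$ steps \cite{lmr}.

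\subsection{Distance-2 coloring and virtual graphs}
Families of overlapping trees arise whenever an algorithm works on a graph other than the network itself. Flin, Halld\'orsson \& Nolin \cite{fhn24} formalize this as a \emph{virtual graph}: a multigraph in which each vertex is represented by a tree in $G$, and each edge is known to a node where two trees meet.

The basic example is \emph{distance-2 coloring}, in which nodes within two hops must get different colors. If $G$ has maximum degree $\Delta$, the greedy algorithm uses $\Delta^2+1$ colors. The difficulty in CONGEST is that a node has only $\Delta$ links through which to learn about $\Delta^2$ competitors, so it cannot even keep track of which colors are still available. A series of randomized algorithms \cite{hkm, hkmn, fhn23, fhn24} has reached $\poly(\log\log n)$ rounds. Deterministically, Halld\'orsson, Kuhn \& Maus \cite{hkm} obtained $(1+\epsilon)\Delta^2$ colors in $\polylog n$ rounds, but needed $O(\Delta^2 + \log^* n)$ rounds for $\Delta^2+1$ colors. The faster algorithms of Barenboim \& Goldenberg \cite{bg} are still polynomial in $\Delta$ for palettes of size $O(\Delta^2)$. We obtain the greedy number of colors in polylogarithmic time:

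\begin{theorem}[Simplified]
\label{thm:d2}
There is a deterministic $O(\log^2 \Delta \log n)$-round CONGEST algorithm for distance-2 coloring with $\Delta^2+1$ colors.
\end{theorem}

This equals the bound of Ghaffari \& Kuhn \cite{gk21} for ordinary $(\Delta+1)$-coloring. The algorithm uses only broadcasts and sums, so Theorem~\ref{thm:trees} carries it over to all virtual graphs:

\begin{theorem}[Simplified]
\label{thm:virtual}
There is a deterministic $(C+D)\polylog n$-round CONGEST algorithm for $(\deg+1)$-list-coloring of a virtual graph with congestion $C$ and dilation $D$.
\end{theorem}

As in \cite{fhn24}, degrees count parallel edges. That paper gives a lower bound of $\Omega(C/\log n + D \log^* n)$ rounds, and a randomized $O(CD \log^4 \log n)$-round algorithm for the lists $\{1, \dots, \deg(v)+1\}$. It leaves general lists open, even for power graphs.

\subsection{Overview and outline}
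The natural way to remove the randomness from random delays is the method of conditional expectations. The obstacle is circularity. To evaluate a choice of delays, a link must know when each packet would reach it, and sending this information along the paths is the very problem we want to solve.

In Section~\ref{sec:delays}, we assume that every node knows its depth in every tree. The delays are then generated by one hash function for each cluster of a network decomposition. The links evaluate these functions locally, so fixing them takes time independent of $C$. A link does not know which cluster is responsible for a given tree, so we first reserve a one-bit slot for every possibility and use these slots to announce the right one.

In Section~\ref{sec:depths}, we remove the assumption on depths. We cut the trees into pieces of height $O(h)$ in which depths are known. A schedule for these pieces lets us merge them into pieces of twice the height, and after $O(\log D)$ stages the trees are whole.

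In Section~\ref{sec:sf}, we treat packets which carry their own routes. A packet is indivisible but its route is not, and all routes can be streamed through the network in $O(C+D)$ steps.

In Sections~\ref{sec:coloring} and \ref{sec:halving}, we give the coloring algorithm. Colors are chosen one bit at a time, and each bit is fixed by conditional expectations along a defective coloring with few colors. The defective coloring itself is constructed in Appendix~\ref{app:defective}.

\subsection{Comparison with related work}
Several ingredients of Section~\ref{sec:delays} are known. Limited independence suffices for random delays \cite{sss}, and Ghaffari \cite{gha} shares the random bits for the delays within clusters. Short seeds have been fixed in CONGEST by aggregating over a tree \cite{cps} or over the clusters of a network decomposition \cite{gk18, dkm, hkm}. In those applications the nodes can evaluate the bad events from the outset, and our contribution is to bring the network into that state within the same time bound. Working upward through distance scales, using each scale to build the next, also appears in the synchronizer of \cite{gt}. Our merging step uses the deterministic coin tossing of Cole \& Vishkin \cite{cv}.

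Bit-by-bit color selection with a potential function is due to Bamberger, Kuhn \& Maus \cite{bkm} and Ghaffari \& Kuhn \cite{gk21}. Their potential requires every vertex to know its remaining palette. We use instead the \emph{slack} potential of Assadi, Chakrabarti, Ghosh \& Stoeckl \cite{acgs}, which was designed for streaming and needs only counts. Their derandomization searches through a global family of hash functions, while the local methods of \cite{gk21, fggkr} round fractional values gradually. We round in a single pass, following the principle of Harris \cite{harris} that a pessimistic estimator can be derandomized along a non-proper coloring if no term of it couples two variables of the same color. For the slack potential, such an estimator loses only a factor of two on each monochromatic edge.

\subsection{Notation and conventions}
We speak of \emph{nodes} and \emph{links} for the network $G$, and of \emph{vertices} and \emph{edges} for a virtual graph. Logarithms are to base two. We write $[\mathcal P]$ for the indicator of a predicate $\mathcal P$.

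A \emph{tree family} is a collection of rooted subtrees of $G$. Each tree $T$ has a name $x_T$ of $O(\log n)$ bits, and trees which share a link have different names. Every node of $T$ knows $x_T$ and knows its parent and children in $T$. The family has congestion $C$ if each link lies in at most $C$ trees, and dilation $D$ if each tree has depth at most $D$. It has \emph{known depths} if every node also knows its depth in each tree containing it. The \emph{level} $\ell_T(e)$ of a link $e \in T$ is the depth of its lower endpoint.

In a \emph{$b$-bit broadcast}, the root of each tree sends a $b$-bit string to all nodes of that tree. In a \emph{$b$-bit convergecast}, each node holds an integer for each of its trees, and each root learns the sum over its tree modulo $2^b$. Unless specified, $b = O(\log n)$.

\subsection{The communication models}
In both models, time is synchronous, nodes have distinct $O(\log n)$-bit identifiers, and local computation is unrestricted. The parameters $n, C, D, \Delta$ are upper bounds known to all nodes, and the topology is unknown. We assume that $C \geq 1$, that $D, \Delta \geq 2$, and that all of them are at most $\poly(n)$.

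In one round of the \emph{CONGEST model}, a node may send $O(\log n)$ bits to each neighbor.

In the \emph{store-and-forward model}, each packet has a distinct $O(\log n)$-bit name, and its source knows its route as a list of node identifiers. In one step, a link carries in each direction either one packet or one control message of $O(D \log n)$ bits, which is the length of a route. Packets cannot be split or combined.

\section{Derandomization of random delays}
\label{sec:delays}
We first describe the kind of schedule we are looking for.

\begin{definition}[timetable]
A \emph{timetable} for a tree family assigns to each tree $T$ a delay $\delta(T) \in \{0, \dots, R-1\}$, known to all nodes of $T$, such that for every link $e$ and integer $t$ at most $\lambda$ trees $T \ni e$ satisfy $\delta(T) + \ell_T(e) = t$. Here $R = O(1 + C/\log n)$ and $\lambda = O(\log n)$ are known to all nodes.
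\end{definition}

Short messages are cheaper under a timetable than long ones, which will be important in Section~\ref{sec:depths}.

\begin{proposition}
\label{prop:use}
Given a timetable, a $b$-bit broadcast or convergecast takes $O(b\,(C/\log n + D))$ rounds.
\end{proposition}
\begin{proof}
Divide time into \emph{frames} $t = 1, \dots, R+D$. In frame $t$, link $e$ carries the strings of the trees $T \ni e$ with $\delta(T) + \ell_T(e) = t$. Both endpoints can list these trees in order of name, so the names need not be sent. A frame thus involves at most $\lambda b$ bits per link, and takes $O(b)$ rounds. Each link of $T$ is served one frame after the link above it, so this performs a broadcast. Running the frames in reverse order with partial sums performs a convergecast.
\end{proof}

The goal of this section is the following result.

\begin{theorem}
\label{thm:known}
For a tree family with known depths, a timetable can be computed deterministically in $O(C + D \log^{10} n)$ rounds of CONGEST.
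\end{theorem}

We use the network decomposition of Rozho\v{n} \& Ghaffari, in the form stated in \cite[Theorem 4.20]{gt}. We have not tried to optimize the resulting exponent of $\log n$.

\begin{theorem}[\cite{rg}]
\label{thm:nd}
For any $k \geq 1$, there is a deterministic $O(k \log^{10} n)$-round CONGEST algorithm which partitions the nodes into clusters, and the clusters into $\kappa = O(\log n)$ classes, so that distinct clusters of the same class are at distance more than $k$. Each cluster comes with a Steiner tree of radius $O(k \log^3 n)$ containing all its nodes, and each link lies in $O(\log^4 n)$ of these Steiner trees.
\end{theorem}

Apply this with $k = 2D$. The \emph{territory} of a cluster $K$ is the set of nodes within distance $D$ of $K$. Territories of the same class are disjoint, and we find them by a breadth-first search of depth $D$ for each class. We say that a link $e$ is \emph{$i$-covered} if both endpoints lie in the territory of one cluster of class $i$, and we denote that cluster by $K_i(e)$.

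All clusters of a given class can compute a sum of $O(\log n)$-bit integers over their territories, and announce the result there, in $O(D \log^7 n)$ rounds. The values first move along the breadth-first forest to the cluster, and then along the Steiner tree, with $O(\log^4 n)$ rounds allowed for each hop.

A \emph{request} at a link $e$ is a triple $(i,x,\ell)$, where $e$ is $i$-covered, $x$ is a name, and $1 \leq \ell \leq D$.

\begin{lemma}
\label{lem:requests}
Let $1 \leq M \leq \poly(n)$ be known to all nodes. Suppose each link $e$ has a set $X_e$ of at most $M$ requests, known to its endpoints, no two of which agree in both $i$ and $x$. There are $R = O(1 + M/\log n)$ and $\lambda = O(\log n)$, and a deterministic $O(D \log^{10} n)$-round algorithm, with the following guarantee. Each cluster $K$ obtains a function $g_K$ from names to $\{0, \dots, R-1\}$, known throughout its territory, and for every link $e$ and integer $t$ fewer than $\lambda$ requests $(i,x,\ell) \in X_e$ satisfy
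\begin{equation}
\label{eq:slot}
g_{K_i(e)}(x) + \ell = t.
\end{equation}
\end{lemma}
\begin{proof}
Let $\lambda = \lceil \log(4 n^2 (12M + D)) \rceil = \Theta(\log n)$, and let $R \geq 1$ be the least power of two with $R \geq 6M/\lambda$. Note that $R \leq 12 M$. Choose $m = O(\log n)$ at least as large as $\log R$ and as the length of a name, and view names as elements of $\F_{2^m}$.

Consider the random process in which each cluster $K$ independently draws a uniform polynomial of degree less than $\lambda$ over $\F_{2^m}$, and $g_K(x)$ consists of the last $\log R$ bits of its value at $x$. The polynomial is described by a seed of $\lambda m$ bits. For any $\lambda$ requests in $X_e$, the values $g_{K_i(e)}(x)$ are independent and uniform: requests with different $i$ use different seeds, and requests with the same $i$ have different names. So, for fixed $e$ and $t$, the probability that $\lambda$ or more requests satisfy Eq.~(\ref{eq:slot}) is at most
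$$
\binom{M}{\lambda} R^{-\lambda} \leq \Bigl( \frac{3M}{\lambda R} \Bigr)^{\lambda} \leq 2^{-\lambda}.
$$
Let $Z_e$ be the number of values $t$ for which this happens, and let $Z = \sum_e Z_e$. Only $t \in \{1, \dots, R+D\}$ can contribute, so $\bE[Z] \leq n^2 (R+D) 2^{-\lambda} \leq 1/4$.

We now fix the seeds in $\kappa \lambda m$ stages. In stage $(i,j)$, every cluster $K$ of class $i$ fixes bit $j$ of its seed and announces it to its territory. Since $Z_e$ depends only on the seeds of the clusters $K_{i'}(e)$, the endpoints of $e$ know all the previously fixed bits which affect it. For each link $e$ with $K_i(e) = K$, the endpoint with the smaller identifier computes the conditional expectation of $Z_e$ under both values of the new bit. It rounds these two numbers down to multiples of $\eta = 1/(2 \kappa \lambda m n^2)$, so that they have $O(\log n)$ bits. The cluster adds them up and takes the value with the smaller sum.

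Each $Z_e$ depends on at most one of the bits fixed in a stage, so the effects of the different clusters add up. For each cluster, the better value of the bit does not increase the conditional expectation, and the chosen value is worse by at most $\eta$ per link. Hence a stage increases the conditional expectation of $Z$ by at most $\eta n^2$. At the end $Z \leq 1/4 + 1/2$, and so $Z = 0$.

There are $O(\log^3 n)$ stages, each taking $O(D \log^7 n)$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:known}]
For a tree $T$, let $K(T)$ be the cluster containing its root, and let $i(T)$ be the class of that cluster. All of $T$ lies in the territory of $K(T)$, so
\begin{equation}
\label{eq:home}
K_{i(T)}(e) = K(T) \qquad \text{for every link $e \in T$.}
\end{equation}

At first only the root knows $i(T)$. To inform the other nodes, apply Lemma~\ref{lem:requests} with $M = \kappa C$ and
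$$
X_e = \{ (i, x_T, \ell_T(e)) : T \ni e \text{ and $e$ is $i$-covered} \}.
$$
Here $R = O(C)$. We run frames $t = 1, \dots, R + D$, and in frame $t$ each request satisfying Eq.~(\ref{eq:slot}) is allotted one bit on its link. The bit for $(i, x_T, \ell_T(e))$ is sent from parent to child in $T$, and it equals one if and only if the parent already knows that $i(T) = i$. Both endpoints know which requests belong to the frame, so a frame takes $O(1)$ rounds.

A bit equal to one is always truthful. By Eq.~(\ref{eq:home}), the requests of $T$ with $i = i(T)$ are served level by level in consecutive frames. By induction on $\ell$, a node at depth $\ell$ therefore knows $i(T)$ after frame $g_{K(T)}(x_T) + \ell$. This part takes $O(C + D)$ rounds.

Now apply Lemma~\ref{lem:requests} again, with $M = C$ and $X_e = \{ (i(T), x_T, \ell_T(e)) : T \ni e \}$. Using the new functions, set $\delta(T) = g_{K(T)}(x_T)$. Every node of $T$ can compute this value, and by Eq.~(\ref{eq:home}) these delays form a timetable.
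\end{proof}

\section{Scheduling without known depths}
\label{sec:depths}
The obvious way to compute depths is a broadcast from the roots, for which we would need a timetable. Instead, we measure depths from intermediate nodes and gradually thin these out.

Suppose that some nodes of a tree $T$, including the root, are designated as \emph{anchors}. For a non-root node $v$, let $a(v)$ be the nearest proper ancestor of $v$ which is an anchor, and let $\gap(v)$ be the distance in $T$ from $v$ to $a(v)$.

\begin{definition}[$h$-anchoring]
The anchors form an \emph{$h$-anchoring} of $T$ if $\gap(v) \geq h$ for every non-root anchor $v$, and $\gap(v) \leq 20 h$ for every non-root node $v$. We require each node to know whether it is an anchor, and each non-root node to know its gap.
\end{definition}

The key step is the following.

\begin{lemma}
\label{lem:double}
Given an $h$-anchoring of every tree in the family, where $h \leq D$, a $2h$-anchoring of every tree can be computed deterministically in $O(C + h \log^{10} n)$ rounds.
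\end{lemma}

We first describe which anchors are kept. Define a rooted forest $F$ on the anchors of $T$, in which $a(v)$ is the parent of $v$ whenever $\gap(v) < 2h$. Let $c$ be a proper coloring of $F$ with colors $\{0, \dots, 5\}$. An anchor $v$ is \emph{kept} if either
\begin{enumerate}
\item[(K1)] $v$ is a root of $F$; or
\item[(K2)] $v$ has a parent $u$ and a grandparent $u'$ in $F$, and $c(u) > \max(c(v), c(u'))$.
\end{enumerate}

\begin{proposition}
\label{prop:kept}
Every anchor reaches a kept anchor by following at most $10$ parent pointers in $F$. The gaps with respect to the kept anchors satisfy both bounds of a $2h$-anchoring.
\end{proposition}
\begin{proof}
Let $v_0, v_1, \dots, v_r$ be a downward path in $F$ on which $v_1, \dots, v_r$ are not kept. By (K2), the sequence $c(v_0), \dots, c(v_r)$ has no interior local maximum. Consecutive terms are distinct, so it consists of a strictly decreasing part followed by a strictly increasing part. With six colors this forces $r \leq 10$. The first claim follows since the roots of $F$ are kept.

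For an anchor $u$, let $\sigma(u)$ be the distance in $T$ to its nearest kept ancestor, where $\sigma(u) = 0$ if $u$ itself is kept. Each parent pointer of $F$ spans fewer than $2h$ links, so $\sigma(u) \leq 20 h$. The new gap of a non-root node $v$ is
\begin{equation}
\label{eq:newgap}
\gap'(v) = \gap(v) + \sigma(a(v)) \leq 40 h.
\end{equation}

Finally, the root of $T$ is kept by (K1); let $v$ be any other kept anchor. In case (K1), we have $\gap'(v) \geq \gap(v) \geq 2h$. In case (K2), the parent $u$ is not a root of $F$ and its color exceeds that of its own parent, so $u$ is not kept. Then $\gap'(v) \geq \gap(v) + \gap(u) \geq 2h$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:double}]
The \emph{piece} of an anchor $u$ is the subtree formed by $u$ and the nodes $v$ with $a(v) = u$. The pieces of $T$ partition its links, so they can all inherit the name $x_T$. The pieces of all the trees then form a tree family of congestion $C$ and dilation $20h$. Its depths are known, since they are the gaps. By Theorem~\ref{thm:known} we obtain a timetable for it in $O(C + h \log^{10} n)$ rounds. By Proposition~\ref{prop:use}, every non-root node $v$ can now receive $b$ bits from $a(v)$ in $O(b\,(C/\log n + h))$ rounds. It suffices to finish with a sequence of such broadcasts whose lengths add up to $O(\log n)$.

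We compute $c$ by the algorithm of Cole \& Vishkin \cite{cv, gps}, starting from the node identifiers. In one iteration, an anchor receives the color of its parent in $F$ and finds the lowest bit position $j$ in which their colors differ; a root of $F$ takes $j=0$. Its new color is $2j$ plus its own bit in position $j$. This keeps the coloring proper, shortens $b$-bit colors to $\lceil \log b \rceil + 1$ bits, and reaches six colors in $O(\log^* n)$ iterations. The first broadcast has $O(\log n)$ bits and each later one has $O(\log \log n)$ bits, so the total is $O(\log n)$.

After two more broadcasts of $O(1)$ bits, every anchor knows whether it is kept. An anchor $u$ which is not kept has $\sigma(u) = \gap(u) + \sigma(a(u))$. By Proposition~\ref{prop:kept}, all anchors know $\sigma$ after ten broadcasts of $O(\log n)$ bits. One last broadcast lets every node evaluate Eq.~(\ref{eq:newgap}).
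\end{proof}

\begin{restated}{thm:trees}
For a tree family of congestion $C$ and dilation $D$, a timetable can be computed deterministically in $O(C \log D + D \log^{10} n)$ rounds of CONGEST, or in $O(C + D \log^{10} n)$ rounds if depths are known. Each subsequent broadcast or convergecast takes $O(C + D \log n)$ rounds.
\end{restated}
\begin{proof}
Making every node an anchor gives a $1$-anchoring. Apply Lemma~\ref{lem:double} for $h = 1, 2, 4, \dots$ as long as $h \leq D$. This takes $O(C \log D + D \log^{10} n)$ rounds in total, and ends with an $h$-anchoring for some $h > D$. No gap exceeds $D$, so the root is now the only anchor and the gaps are the depths. The claims follow from Theorem~\ref{thm:known} and Proposition~\ref{prop:use}.
\end{proof}

\section{Store-and-forward packet routing}
\label{sec:sf}
In the store-and-forward model, an intermediate node does not even know that a packet will visit it. We send the routes ahead of the packets, in the manner of wormhole routing.

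\begin{restated}{thm:packets}
In the store-and-forward model, there is a deterministic algorithm which delivers any set of packets with simple paths of congestion $C$ and dilation $D$ in $O(C + D \log^{10} n)$ steps. Packets move only forward along their paths, and each one waits $O(\log n)$ steps at each intermediate node.
\end{restated}
\begin{proof}
For a packet with name $x$ and path $v_0, \dots, v_r$, the source prepares the records $\rho_j = (x, j, v_{j+1})$ for $j = 1, \dots, r$, where $v_{r+1}$ is a null symbol. We proceed in phases. The source sends $\rho_j$ to $v_1$ in phase $j$. A node keeps the first record it receives with name $x$, and reads its depth and successor from it. It forwards each later record with that name to the successor, one phase after receiving it.

By induction on $i$, the records which reach $v_i$ are $\rho_i, \dots, \rho_r$, and $\rho_j$ arrives in phase $i + j - 1$. Thus $v_i$ keeps $\rho_i$, and the process ends within $2D$ phases. In each phase, a link carries at most one record for each path through it. A control message holds $D$ records, so a phase takes $\lceil C/D \rceil$ steps, and the total is $O(C + D)$.

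The paths now form a tree family with known depths. We compute a timetable by Theorem~\ref{thm:known}, using control messages. Finally we move the packets as in Proposition~\ref{prop:use}, with $\lambda$ steps per frame. This takes $\lambda (R + D) = O(C + D \log n)$ steps, and a packet which has left its source crosses one link in every frame.
\end{proof}

\section{List-coloring of virtual graphs and applications}
\label{sec:coloring}
A \emph{virtual graph} \cite{fhn24} is a loopless multigraph $H$ together with a tree family $\{T_v : v \in V(H)\}$ whose names are all distinct. Each edge $uv$ has a \emph{handler}: a node lying in both $T_u$ and $T_v$ which knows about the edge. The root of $T_v$ makes the decisions for $v$. In the \emph{$(\deg+1)$-list-coloring} problem, this root holds a list $L(v) \subseteq \{0, \dots, Q-1\}$ with $|L(v)| > \deg(v)$, and we must properly color $H$ from the lists. We assume that $Q \leq \poly(n)$ is known to all nodes and, after rounding up, that $Q = 2^q$ with $q \geq 1$.

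Our algorithm communicates only through \emph{aggregation steps}. In such a step, every vertex broadcasts $O(\log n)$ bits on its tree. The handler of each edge then computes an $O(\log n)$-bit integer for each of the two endpoints, and every vertex learns the sum over its incident edges. This amounts to one broadcast and one convergecast. We show the following:

\begin{theorem}
\label{thm:steps}
There is a deterministic algorithm for $(\deg+1)$-list-coloring which uses $O(\log^2 Q \log n)$ aggregation steps.
\end{theorem}

Suppose we have a proper partial coloring from the lists, with uncolored vertex set $U$, and each colored vertex has broadcast its color. Following \cite{acgs}, define the \emph{slack} of $v \in U$ in a set $I$ of colors by
$$
s(v,I) = |L(v) \cap I| - \#\{\text{edges } uv : u \text{ has a color in } I\}.
$$
This may be negative. It is additive over disjoint sets $I$, and for an interval $I$ it can be computed in one aggregation step. The handlers do not need to know $L(v)$ for this.

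A \emph{state of rank $i$} assigns to each $v \in U$ a dyadic interval $I_v$ of $2^{q-i}$ colors such that $s_v := s(v,I_v) \geq 1$. An edge $uv$ is \emph{active} if $u,v \in U$ and $I_u = I_v$. The potential of the state is
$$
\Phi = \sum_{e \text{ active}} \phi_e, \qquad \text{where } \phi_e = \frac{1}{s_u} + \frac{1}{s_v} \text{ for } e = uv.
$$

\begin{lemma}
\label{lem:halve}
Suppose we are given a proper coloring of $H$ with $O(Q^4)$ colors, and a state of rank $i < q$ with potential $\Phi$. In $O(q)$ aggregation steps we can compute a state of rank $i+1$ with potential at most $(1 + \frac{1}{4q}) \Phi$.
\end{lemma}

We prove this in Section~\ref{sec:halving}. Here we derive the coloring results from it.

\begin{proof}[Proof of Theorem~\ref{thm:steps}]
The auxiliary proper coloring is computed once, in $O(q \log n)$ steps, by Proposition~\ref{prop:linial} in the appendix. We show that a further $O(q^2)$ steps color at least a third of $U$. Since $H$ has at most $\poly(n)$ vertices, $O(\log n)$ repetitions then suffice.

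Start with $I_v = \{0, \dots, Q-1\}$ for all $v \in U$. If $\deg_U(v)$ denotes the number of edges from $v$ to $U$, then $s_v \geq \deg_U(v) + 1$. So this is a state of rank $0$, and its potential is $\sum_{v \in U} \deg_U(v)/s_v \leq |U|$. Applying Lemma~\ref{lem:halve} $q$ times gives a state of rank $q$ with potential at most $\exp(1/4) |U| \leq \frac43 |U|$.

Each $I_v$ is now a single color. Since $s_v \geq 1$, this color lies in $L(v)$, no colored neighbor of $v$ uses it, and in fact $s_v = 1$. Hence $\phi_e = 2$ for every active edge, and there are at most $\frac23 |U|$ active edges. The handler of each active edge rejects the endpoint with the smaller name, which takes one step. At least $|U|/3$ vertices are not rejected. No active edge joins two of them, so they can all adopt their colors.
\end{proof}

\begin{restated}{thm:d2}
Suppose each node $v$ of $G$ has a list of more than $\sum_{w \in N(v)} \deg(w)$ colors from a color space $\{0, \dots, Q-1\}$ with $Q \leq \poly(\Delta)$, where $N(v)$ is its set of neighbors. There is a deterministic $O(\log^2 \Delta \log n)$-round CONGEST algorithm to find a distance-2 coloring from these lists. In particular, this applies to the common list of $\Delta^2+1$ colors.
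\end{restated}
\begin{proof}
Define $H$ on the node set of $G$, and let $T_v$ be the star centered at $v$. For each link $uv$ we include an edge $uv$, handled by the endpoint with the smaller identifier. For each node $w$ and each pair $\{u,v\} \subseteq N(w)$ we include an edge $uv$, handled by $w$. The proper colorings of $H$ are the distance-2 colorings of $G$, and
$$
\deg_H(v) = \deg(v) + \sum_{w \in N(v)} (\deg(w) - 1) = \sum_{w \in N(v)} \deg(w) \leq \Delta^2.
$$
The stars have congestion $2$ and depth $1$, so an aggregation step takes $O(1)$ rounds. Now apply Theorem~\ref{thm:steps}.
\end{proof}

\begin{restated}{thm:virtual}
For a virtual graph of congestion $C$ and dilation $D$, there is a deterministic CONGEST algorithm for $(\deg+1)$-list-coloring in $O(C \log^2 Q \log n + D \log^{10} n)$ rounds.
\end{restated}
\begin{proof}
Compute a timetable by Theorem~\ref{thm:trees}. Each of the $O(\log^2 Q \log n)$ steps of Theorem~\ref{thm:steps} then takes $O(C + D \log n)$ rounds. The bound follows since $\log D$ and $\log Q$ are $O(\log n)$.
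\end{proof}

\section{Proof of Lemma~\ref{lem:halve}}
\label{sec:halving}
Each $v \in U$ computes and broadcasts its slacks $s_v^0$ and $s_v^1$ in the two halves of $I_v$. Let
$$
S_v = \max(s_v^0, 0) + \max(s_v^1, 0) \geq s_v \geq 1.
$$
Consider the random process in which every $v$ independently picks a half $X_v \in \{0,1\}$, with $\Pr(X_v = b) = \max(s_v^b, 0)/S_v$. Every outcome of positive probability is a state of rank $i+1$, with potential
$$
\Phi' = \sum_{uv \text{ active}} [X_u = X_v] \Bigl( \frac{1}{s_u^{X_u}} + \frac{1}{s_v^{X_v}} \Bigr).
$$
Here and below, ``active'' refers to the given state of rank $i$.

We will fix the variables $X_v$ in $O(q)$ batches, given by the following defective coloring. It is an adaptation of known constructions to aggregation steps, and the proof appears in Appendix~\ref{app:defective}.

\begin{lemma}
\label{lem:defective}
Suppose we are given a proper coloring of $H$ with $O(Q^4)$ colors, and each edge has a non-negative integer weight of at most $\poly(n)$, known to its handler. Let $W$ be the total weight. In $O(q)$ aggregation steps we can compute a coloring $\chi$ with $O(q)$ colors whose monochromatic edges have total weight at most $W/(16q)$.
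\end{lemma}

Give each active edge $e = uv$ the weight $\lceil Q/s_u \rceil + \lceil Q/s_v \rceil$, and all other edges weight zero. Since $1 \leq s_u, s_v \leq Q$, this weight lies between $Q \phi_e$ and $2Q\phi_e$. Let $\chi$ be the coloring from Lemma~\ref{lem:defective}, and let $B$ be the set of active edges which are monochromatic under $\chi$. Then
\begin{equation}
\label{eq:mono}
\sum_{e \in B} \phi_e \leq \frac{1}{Q} \cdot \frac{2 Q \Phi}{16 q} = \frac{\Phi}{8q}.
\end{equation}

The two endpoints of an edge in $B$ will decide at the same time, so neither can react to the other. We simply charge such an edge as though it stayed active whatever they choose. That is, for an active edge $e = uv$ we define
$$
Y_e = [\, e \in B \text{ or } X_u = X_v \,] \Bigl( \frac{1}{s_u^{X_u}} + \frac{1}{s_v^{X_v}} \Bigr), \qquad\qquad Y = \sum_{e \text{ active}} Y_e.
$$
Clearly $\Phi' \leq Y$ for every outcome.

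\begin{proposition}
\label{prop:expect}
We have $\bE[Y] \leq (1 + \frac{1}{8q}) \Phi$.
\end{proposition}
\begin{proof}
Whenever $s_u^b > 0$, we have $\Pr(X_u = b)/s_u^b = 1/S_u \leq 1/s_u$. Therefore
$$
\bE\Bigl[ \frac{[X_u = X_v]}{s_u^{X_u}} \Bigr] \leq \sum_{b} \frac{\Pr(X_v = b)}{s_u} = \frac{1}{s_u}, \qquad\qquad \bE\Bigl[ \frac{1}{s_u^{X_u}} \Bigr] \leq \frac{2}{s_u}.
$$
The same holds with $u$ and $v$ exchanged. So $\bE[Y_e] \leq \phi_e$ for $e \notin B$, and $\bE[Y_e] \leq 2 \phi_e$ for $e \in B$. Now sum over $e$ and use Eq.~(\ref{eq:mono}).
\end{proof}

\begin{proposition}
\label{prop:fix}
In $O(q)$ aggregation steps we can find an outcome of positive probability with $Y \leq \bE[Y] + \frac{\Phi}{8q}$.
\end{proposition}
\begin{proof}
We go through the color classes of $\chi$ in order. Suppose that the vertices of the earlier classes have fixed and broadcast their values, and condition on these values. Let $A$ be the set of vertices of $U$ in the current class. For $v \in A$ and $b$ with $s_v^b > 0$, define
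$$
f_v(b) = \sum_{\substack{e \ni v \text{ active} \\ e \notin B}} \bE[Y_e \mid X_v = b] \; + \sum_{\substack{e \ni v \\ e \in B}} \frac{1}{s_v^b}.
$$
An active edge outside $B$ has at most one endpoint in $A$. For an edge in $B$, the variable $Y_e$ is a sum of two terms which each depend on one endpoint. Hence
$$
\bE[\, Y \mid (X_v)_{v \in A} \,] = y + \sum_{v \in A} f_v(X_v),
$$
where $y$ does not depend on $(X_v)_{v \in A}$. So if every $v \in A$ minimizes $f_v$, the conditional expectation of $Y$ does not increase.

Each term of $f_v(b)$ is determined by values which the two endpoints of the edge have broadcast, so the handler can compute it. The term lies in $[0,2]$, and the handler rounds it down to a multiple of $\eta = 1/(8qQ)$. In two aggregation steps, $v$ learns the rounded sums, and it picks an admissible $b$ with the smallest one. This misses the minimum of $f_v$ by at most $\eta$ for each active edge at $v$.

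Over all classes, the loss is at most $2\eta$ per active edge. Since $\phi_e \geq 2/Q$ for each such edge, the total loss is at most $\eta Q \Phi = \Phi/(8q)$. Each of the $O(q)$ classes takes $O(1)$ steps.
\end{proof}

Propositions~\ref{prop:expect} and \ref{prop:fix} give a state of rank $i+1$ with $\Phi' \leq Y \leq (1 + \frac{1}{4q}) \Phi$, in $O(q)$ steps altogether. This proves Lemma~\ref{lem:halve}.

\appendix

\section{Proof of Lemma~\ref{lem:defective}}
\label{app:defective}
We use the polynomial color reduction of Linial \cite{linial}, in its defective and weighted forms \cite{kuhn, ks}, with the binary search of Barenboim \& Goldenberg \cite{bg}. The last reduction is that of Barenboim, Elkin \& Goldenberg \cite{beg}, which was applied to weighted graphs in \cite{gk21, fggkr}. We write $w(v)$ for the total weight of the edges at $v$, so that $\sum_v w(v) = 2W$. When one coloring is replaced by another, we call an edge \emph{spoiled} if it is monochromatic in the new coloring but not in the old one.

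\begin{proposition}
\label{prop:poly}
Let $p \leq \poly(n)$ be a prime and let $1 \leq d < p$. In $O(\log p)$ aggregation steps, a coloring with at most $p^{d+1}$ colors can be replaced by one with $p^2$ colors so that the spoiled edges at each vertex $v$ have weight at most $d\,w(v)/p$. In particular, their total weight is at most $dW/p$.
\end{proposition}
\begin{proof}
Identify the old colors with distinct polynomials of degree at most $d$ over $\F_p$, and let $P_v$ be the polynomial of $v$. For $z \in \F_p$, let $\gamma_v(z)$ be the weight of the edges $uv$ with $P_u \neq P_v$ and $P_u(z) = P_v(z)$. Distinct polynomials agree in at most $d$ points, so the average of $\gamma_v$ is at most $d\,w(v)/p$.

For any interval $J \subseteq \{0, \dots, p-1\}$ of its choice, $v$ can learn $\sum_{z \in J} \gamma_v(z)$ in one step. It repeatedly splits its interval into two nearly equal parts and keeps the one with the smaller average. After $O(\log p)$ steps it has a point $z_v$ with $\gamma_v(z_v) \leq d\,w(v)/p$. Its new color is $(z_v, P_v(z_v))$, and every spoiled edge at $v$ is counted in $\gamma_v(z_v)$.
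\end{proof}

\begin{proposition}
\label{prop:linial}
A proper coloring of $H$ with $O(Q^4)$ colors can be computed in $O(q \log n)$ aggregation steps.
\end{proposition}
\begin{proof}
The names give a proper coloring with $\poly(n)$ colors. Given a proper coloring with $M$ colors, apply Proposition~\ref{prop:poly} with unit weights, $d = \lceil \log M \rceil$, and a prime $p \in (dQ, 2dQ]$. Since $\deg(v) < Q$, no edge is spoiled, and at most $(2Q\lceil \log M \rceil)^2$ colors remain. After $O(\log^* n)$ iterations this is $O(Q^4)$. Each iteration takes $O(q + \log \log n)$ steps.
\end{proof}

\begin{proposition}
\label{prop:lines}
Let $p \leq \poly(n)$ be a prime. In $O(p)$ aggregation steps, a coloring with at most $p(p-1)$ colors can be replaced by one with $p$ colors so that the spoiled edges have total weight at most $4W/p$.
\end{proposition}
\begin{proof}
Identify the old color of $v$ with a pair $(\alpha_v, \beta_v) \in \F_p^2$ with $\alpha_v \neq 0$. At time $t = 0, \dots, p-1$, each undecided vertex $v$ tries the color $\alpha_v t + \beta_v$. An edge $uv$ with distinct old colors \emph{blocks} $v$ at time $t$ if $u$ tries the same color at time $t$, or has already decided on that color. The vertex $v$ decides on its trial color as soon as the blocking edges have weight at most $2w(v)/p$. Each value of $t$ takes $O(1)$ steps.

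An edge blocks $v$ at most twice, because two distinct lines meet at most once and $v$ tries each color at most once. By averaging, every vertex decides within the $p$ trials. A spoiled edge blocks the endpoint which decides later (or both, in a tie) at the time of that decision. So the spoiled weight is at most $\sum_v 2w(v)/p = 4W/p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:defective}]
Let $k = 16q$, and let $M = O(Q^4)$ be the number of colors in the given proper coloring. We reduce the number of colors three times; the required primes exist by Bertrand's postulate.

First, apply Proposition~\ref{prop:poly} with $d = \lceil \log M \rceil = O(q)$ and a prime $p_1 \in [8kd, 16kd]$. This spoils weight at most $W/(8k)$ and leaves $p_1^2$ colors, where $p_1 = O(q^2)$.

Second, apply Proposition~\ref{prop:poly} with $d = 3$ and a prime $p_2 = O(q)$ satisfying $p_2 \geq \max(24k, \sqrt{p_1})$. This is allowed since $p_2^4 \geq p_1^2$. It spoils weight at most $W/(8k)$ and leaves $p_2^2$ colors.

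Third, apply Proposition~\ref{prop:lines} with a prime $p_3 \in (p_2, 2p_2]$, noting that $p_3(p_3 - 1) \geq p_2^2$. This spoils weight at most $W/(6k)$ and leaves $p_3 = O(q)$ colors.

Every edge which is monochromatic at the end was spoiled by one of the three reductions, so these edges have total weight at most $W/k$. The number of steps is $O(\log p_1 + \log p_2 + p_3) = O(q)$.
\end{proof}

\end{document}
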